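\documentclass[leqno,10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\co}{\colon\thinspace}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\wgt}{\mathrm{wgt}}
\newcommand{\gen}{\mathfrak{genus}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\coind}{\mathrm{coind}}
\newcommand{\dist}{\mathrm{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{questions}[thm]{Questions}

\begin{document}

\keywords{$p$-Laplacian, variational eigenvalues, Schwarz genus, weights of cohomology classes}
\subjclass[2020]{Primary 35P30, 55M30; Secondary 35J92, 58E05.}

\title[Variational eigenvalues]{Variational eigenvalues of the $p$-Laplacian\\
and weights of cohomology classes}
\author{Claude}
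\date{Autonomous unpublished manuscript}

\begin{abstract}
The three standard minimax sequences of Dirichlet eigenvalues of the
$p$-Laplacian always share their first three terms. Using weights of
cohomology classes, we show that for every $p\neq 2$ and $k\geq 4$ there is
a smooth bounded domain on which their $k$-th terms are pairwise distinct.
The domain may be chosen to have any number of eigenvalues missed by all
three sequences.
\end{abstract}

\maketitle

\section{Introduction.}

The $p$-Laplacian is the basic example in nonlinear spectral theory. Let
$\Omega\subset\R^n$ be a bounded domain and let $1<p<\infty$. A number
$\lambda$ is an {\em eigenvalue} if the equation
\begin{equation}
-\mathrm{div}(|\nabla u|^{p-2}\nabla u)=\lambda|u|^{p-2}u
\end{equation}
has a non-zero weak solution $u\in W^{1,p}_0(\Omega)$. The eigenvalues are
the critical values of the {\em Rayleigh quotient}
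$R(u)=\int|\nabla u|^p/\int|u|^p$ on the manifold
$M=\{u\in W^{1,p}_0(\Omega)\mid\int|u|^p=1\}$. To find them one imitates the
Courant--Fischer formula, replacing the dimension of a subspace by a
topological index $i(A)$ of a compact symmetric set $A\subset M$:
\begin{equation}\label{minimax}
\inf_{i(A)\geq k}\;\max_{u\in A}R(u),\qquad k=1,2,\ldots
\end{equation}
Three indices are in common use (see Section 2). The Krasnosel'skii genus
gives the classical Lusternik--Schnirelmann eigenvalues $\lambda_k$
\cite{GP}. The cohomological index of Fadell and Rabinowitz \cite{FR} gives
the eigenvalues $\mu_k$ of K.\ Perera \cite{Per}, which are suited to Morse
theory. Odd images of spheres give the eigenvalues $\nu_k$ of P.\ Dr\'abek
and S.\ Robinson \cite{DR}, which are suited to resonance problems. They
satisfy $\lambda_k\leq\mu_k\leq\nu_k$. General accounts of the subject are
\cite{Lin} and \cite{PAO}.

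Equality is known when $p=2$, when $n=1$, and when $k\leq 2$. Whether the
three sequences coincide in general is a long-standing question, and to our
knowledge no domain has been found on which any two of them differ. An older
question asks whether such a sequence contains every eigenvalue. Negative
answers to this second question are known for periodic problems with a
potential (Binding and Rynne \cite{BR}) and for graphs (Amghibech
\cite{Amg}, Zhang \cite{Zha}). For the Dirichlet problem itself, a recent
preprint of V.\ Bobkov \cite{Bob} finds a non-variational eigenvalue on
certain rectangles, when $p$ is slightly larger than $2$.

The Krasnosel'skii genus is the Schwarz genus \cite{Sch} of a double cover,
and the cohomological index is its mod $2$ cup-length estimate. In
\cite{Gra}, M.\ Grant improves on the cup-length estimate for the genus of a
fibration by means of the {\em weight} of a cohomology class, which he
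characterises in terms of fibred joins. (Weights were defined in \cite{FG},
following \cite{FH}.) We apply this idea to the sublevel sets of $R$. Suppose
that
\begin{equation}\label{range}
n\geq 3,\qquad 1<p\leq n,\qquad p\neq 2.
\end{equation}
We prove that {\em for every $k\geq4$ there is a smooth bounded domain in
$\R^n$ on which}
\begin{equation}\label{chain}
\nu_{k-1}<\lambda_k<\mu_k<\nu_k<\lambda_{k+1}.
\end{equation}
The interval $(\mu_k,\nu_k)$, which meets none of the sequences, can be made
to contain as many eigenvalues as we please. On other domains
$\lambda_k<\mu_4$, with $k$ arbitrarily large. The restriction on $k$ is
sharp, since we also prove that {\em $\lambda_3=\mu_3=\nu_3$ on every
domain}. Thus both questions have a negative answer for every $p\neq2$. We do
not treat planar domains, or dimensions $n<p$.

In Section 2 we use weights to separate the genus from the cohomological
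index, in a way which survives suspension. In Section 3 we show that sublevel
sets of $R$ behave like suspensions, which settles the case $k=3$. We then
state the main Theorem \ref{main}, that every suspension occurs. Its proof
occupies Section 4, and the examples are given in Section 5.

\section{Weights and the genus of a double cover.}

This Section contains the topology we need, all of which is classical in
substance. {\em By a free space we mean a metrisable space $X$ with a fixed
point free involution $x\mapsto-x$. A free complex is a free space which is a
finite simplicial complex, with simplicial involution. Equivariant continuous
maps are called odd, and ordinary cohomology is \v{C}ech cohomology.}

Let $\pi\co X\to\overline X$ be the projection to the orbit space and $L$ the
associated real line bundle. We write $w\in H^1(\overline X;\Z/2)$ for the
Stiefel--Whitney class of $L$, and $e\in H^1(\overline X;\widetilde\Z)$ for
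its Euler class with twisted integer coefficients. The three indices are
\begin{eqnarray*}
\gen(X)&=&\inf\{k\mid\textrm{there is an odd map }X\to S^{k-1}\},\\
\ind(X)&=&\inf\{k\mid w^k=0\},\\
\coind(X)&=&\sup\{k\mid\textrm{there is an odd map }S^{k-1}\to X\}.
\end{eqnarray*}
None of them decreases along an odd map, each equals $k$ on $S^{k-1}$, and
so $\coind\leq\ind\leq\gen$. Inserted in (\ref{minimax}) they give
$\lambda_k$, $\mu_k$ and $\nu_k$, in the order displayed.

The $k$-fold fibred join $\pi(k)$ of $\pi$ is the sphere bundle of $kL$. Its
sections are the odd maps $X\to S^{k-1}$, so $\gen(X)$ is the Schwarz genus
of $\pi$. We adopt the description of weight in Proposition 2.4 of
\cite{Gra} as our definition, allowing local coefficients and generalised
cohomology theories.

\begin{defn}
The {\em weight} of a non-zero cohomology class $u$ on $\overline X$ is
$\wgt(u)=\sup\{k\mid\pi(k)^*(u)=0\}$.
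\end{defn}

\begin{prop}\label{weight}
Let $X$ be a free complex. Then $\gen(X)>\wgt(u)$ for every non-zero class
$u$. When they are non-zero, $e^k$ has weight at least $k$, and
$(1-L\otimes\C)^s\in K^0(\overline X)$ has weight at least $2s$.
\end{prop}

\begin{proof}
If $k\geq\gen(X)$ then $\pi(k)$ has a section, so $\pi(k)^*$ is injective.
The two classes named are the Euler classes of $kL$ and of
$s(L\otimes\C)\cong 2sL$, and an Euler class vanishes on the corresponding
sphere bundle.
\end{proof}

By the Gysin sequence, the mod $2$ classes of weight at least $k$ are the
non-zero multiples of $w^k$. To improve on $\ind(X)$ we must therefore use
other coefficients. Let $P_m=\R P^{2m-1}=S(\C^m)/\pm1$, with the involution
induced by multiplication by $\sqrt{-1}$. These spaces were studied by Conner
and Floyd \cite{CF}, and their genus was determined by Stolz \cite{Sto}. The
following simple estimate is enough for us.

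\begin{prop}\label{lens}
Let $m\geq2$. Then $\ind(P_m)=2$, the class $e^2$ is non-zero on
$\overline{P}_m$, and $\gen(P_m)>2s$ whenever $2s<m$.
\end{prop}

\begin{proof}
The orbit space is the lens space $S^{2m-1}/(\Z/4)$, and $L\otimes\C=t^2$
where $t$ is the standard complex line bundle. Hence $e^2=\pm2c_1(t)$ is the
element of order two in $H^2(\overline P_m;\Z)=\Z/4$. Its reduction $w^2$ is
zero, while $w\neq0$ because $P_m$ is connected. Finally
$$K^0(\overline P_m)=\Z[t]/(t^4-1,(1-t)^m)$$
(\cite{Ati}, Section 2.7). Putting $t=\sqrt{-1}$ sends $(1-t^2)^s$ to $2^s$,
which is not divisible by $(1-\sqrt{-1})^m$ if $2s<m$. Now apply Proposition
\ref{weight}.
\end{proof}

Joins of free spaces carry the diagonal involution, and we write
$\Sigma Y=S^0\ast Y$ for the suspension.

\begin{prop}\label{join}
Let $Y$ be a free complex and $X=S^{j-1}\ast Y$, and let $i,j\geq1$. Then
$e^{i+j}$ vanishes on $\overline X$ if and only if $e^i$ vanishes on
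$\overline Y$. The same holds for $w$, so that $\ind(X)=\ind(Y)+j$.
\end{prop}

\begin{proof}
We use Borel cohomology for $G=\Z/2$. The kernel of
$H^*_G(\mathrm{pt})\to H^*_G(Y)$ is the image of $H^*_G(CY,Y)$, where $CY$ is
the cone. Since $(CX,X)\cong(D^j,S^{j-1})\times(CY,Y)$, the Thom isomorphism
shows that the kernel for $X$ is $e^j$ times the kernel for $Y$. It remains
to note that $H^i_G(\mathrm{pt};\widetilde\Z^{\otimes i})$ has order two and
is generated by $e^i$, for every $i\geq1$. The proof for $w$ is the same.
\end{proof}

\section{Sublevel sets of the Rayleigh quotient.}

We now relate the indices to eigenvalues. The following standard principle
comes from the Palais--Smale condition and the symmetric deformation lemma on
$C^1$ manifolds.

\begin{thm}[see \cite{Gho}, \cite{DR}]\label{principle}
Let $\mathcal F$ be a non-empty family of non-empty compact symmetric subsets
of $M$, closed under taking images by odd maps $M\to M$. Then
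$\inf_{A\in\mathcal F}\max_AR$ is an eigenvalue.
\end{thm}

In particular each non-empty free complex $Z$ gives an eigenvalue
$$c(Z)=\inf\{\max R\circ g\mid g\co Z\to M\textrm{ odd}\},$$
and $\nu_k=c(S^{k-1})$.

\begin{defn}
Let $f$ be an even function on a free space, $X$ a free complex, and $a<b$.
We say that $f$ {\em displays $X$ on $[a,b]$} if there are odd maps
$$X\to\{f\leq a\}\qquad\textrm{and}\qquad\{f\leq b\}\to X.$$
\end{defn}

For $f=R$ it makes no difference whether the free space is $M$ or
$W^{1,p}_0(\Omega)-\{0\}$. Monotonicity of the indices gives the next
Proposition at once.

\begin{prop}\label{read}
Suppose $R$ displays $X$ on $[a,b]$. Then $\lambda_k\leq a$ if
$k\leq\gen(X)$, and $\lambda_k\geq b$ otherwise. The same holds for $\mu_k$
and $\ind(X)$. Likewise $c(Z)\leq a$ if there is an odd map $Z\to X$, and
$c(Z)\geq b$ otherwise.
\end{prop}

Splitting a function into positive and negative parts restricts the complexes
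which can be displayed. The deformations in the next proof are familiar from
the study of the second eigenvalue \cite{CFG}, \cite{BF}.

\begin{thm}\label{three}
For every bounded domain, every $1<p<\infty$ and $k\leq3$ we have
$\lambda_k=\mu_k=\nu_k$.
\end{thm}

\begin{proof}
The case $k=1$ is trivial. Let $k=2$ or $3$, let $c>\lambda_k$, and put
$S=\{u\in M\mid R(u)<c\}$. Then $\gen(S)\geq k$, and it suffices to find an
odd map $S^{k-1}\to S$. Define
$$h(u)=\max\Big\{0,\;c\int(u^+)^p-\int|\nabla u^+|^p\Big\},\qquad
P=\{u\in S\mid h(u)>0\}.$$
Then $P$ is open and $S=P\cup-P$. Let $Y=P\cap-P$. An odd map
$g\co Y\to S^{i-1}$ gives an odd map
$$S\to\R^{i+1}-\{0\},\qquad u\mapsto\big(h(u)-h(-u),\;h(u)h(-u)g(u)\big),$$
whose second entry is understood to be zero outside $Y$. Hence
$\gen(Y)\geq k-1$. In particular $Y$ is non-empty. If $k=3$ then some
component of $Y$ is symmetric, for otherwise $Y$ would have an odd map to
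$S^0$. As $Y$ is open in $M$, that component contains a path from some $u$ to
$-u$. In both cases we obtain an odd map $S^{k-2}\to Y$.

The inclusion $P\to S$ is null-homotopic. First deform $u$ to $u^+$ through
the normalised functions $u^+-su^-$, $0\leq s\leq1$. They lie in $S$, since
before normalisation the value of $\int|\nabla v|^p-c\int|v|^p$ on them is
affine in $s^p$ and negative at both ends. Next fix a non-negative $u_0\in S$,
and deform each non-negative $u\in S$ to $u_0$ through
$u_s=((1-s)u^p+su_0^p)^{1/p}$. This homotopy is continuous by the chain rule
and dominated convergence. It stays in $S$ because H\"older's inequality
gives $|\nabla u_s|^p\leq(1-s)|\nabla u|^p+s|\nabla u_0|^p$.

The map $S^{k-2}\to Y$ therefore extends to a map of the upper hemisphere of
$S^{k-1}$ into $S$, and we extend it to the lower hemisphere by symmetry.
\end{proof}

Our main result is that all suspensions can be displayed. By a {\em
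perforated ball} we mean an open ball from which finitely many disjoint
closed balls in its interior have been removed.

\begin{thm}\label{main}
Assume {\rm(\ref{range})}, and let $Y_1\subset\cdots\subset Y_r$ be non-empty
invariant subcomplexes of a free complex. Then there is a perforated ball
$\Omega\subset\R^n$ whose Rayleigh quotient displays each $\Sigma Y_l$ on
some interval.
\end{thm}

\section{Construction of domains.}

In this Section we prove Theorem \ref{main}. We first show that the Rayleigh
quotient of any weighted graph is imitated by that of a perforated ball
(Proposition \ref{graph}), and then find suitable graphs. The use of graphs
to prescribe a finite part of a linear spectrum is due to Colin de Verdi\`ere
\cite{CdV}. {\em We assume {\rm(\ref{range})} throughout.}

\begin{defn}\label{close}
Let $f\co\R^N-\{0\}\to\R$ be continuous, with $f(st)=f(t)$ for all real
$s\neq0$. A function $Q$ on $W^{1,p}_0(\Omega)-\{0\}$ is {\em
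$\varepsilon$-close} to $f$ if there are an injective linear map
$\iota\co\R^N\to W^{1,p}_0(\Omega)$ and a continuous linear map
$\tau\co L^p(\Omega)\to\R^N$ such that

{\bf (i)} $Q(\iota t)<f(t)+\varepsilon$ for all $t\neq0$;

{\bf (ii)} if $Q(u)\leq1/\varepsilon$, then $\tau u\neq0$ and
$f(\tau u)<Q(u)+\varepsilon$.

\noindent We call $f$ {\em realisable} if for each $\varepsilon>0$ there are
a perforated ball and constants $\alpha>0$, $\beta\in\R$ such that
$\alpha R+\beta$ is $\varepsilon$-close to $f$.
\end{defn}

Realisability is preserved by uniform limits and by linear changes of
variable. If $f$ displays $X$ on $[a,b]$ and $\varepsilon$ is small, then
composing with $\iota$ and $\tau$ shows that $Q$ displays $X$ on
$[a+\varepsilon,b-\varepsilon]$. It therefore suffices to find a realisable
$f$ which displays every $\Sigma Y_l$.

\begin{prop}\label{graph}
Let $E(t)=\sum_{i<j}g_{ij}|t_i-t_j|^p$ with $g_{ij}\geq0$, and let $m_i>0$
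and $c_i\in\R$. Then the function
$$f(t)=\frac{E(t)+\sum_ic_im_i|t_i|^p}{\sum_im_i|t_i|^p}$$
is realisable.
\end{prop}

\begin{proof}
Fix $\varepsilon>0$. We represent the edges by thin gaps between certain sets
$K_i$, concentrate the mass on these sets by means of a potential, and
finally replace the potential by holes.

{\bf Step 1} (The edges). Since $n\geq3$, the graph with an edge $ij$ for
each $g_{ij}>0$ embeds smoothly in a ball $B$. Cut each edge at its midpoint
and thicken the pieces. This gives disjoint connected open sets
$U_1,\ldots,U_N$, with smooth boundaries and with closures in $B$. We arrange
that the closures meet only in pairwise disjoint flat $(n-1)$-discs
$D_{ij}=\overline U_i\cap\overline U_j$, of area $ag_{ij}$ for one small
constant $a>0$.

Let $s_i$ be the signed distance to $\partial U_i$, positive in $U_i$. Let
$\rho\co\overline B\to(0,1]$ be smooth and equal to $1$ near the discs. For
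small $\ell>0$ put
$$K_i=\{s_i>\ell/2\},\qquad
\psi_i=\max\big\{0,\min\{1,\;1-\rho\cdot(1/2-s_i/\ell)\}\big\}.$$
The $K_i$ are connected, with smooth boundaries and disjoint closures. The
Lipschitz function $\psi_i$ has compact support in $B$ and equals $1$ on
$K_i$. It vanishes on $K_j$ for $j\neq i$. Indeed, a point of $K_j$ within
$O(\ell)$ of $U_i$ is near $D_{ij}$, so there $\rho=1$ and $s_i<-\ell/2$.

Write $\psi_t=\sum t_i\psi_i$ and $A=a\ell^{1-p}$. On the cylinder
$D_{ij}\times(-\ell/2,\ell/2)$, which joins $\partial K_i$ to
$\partial K_j$, the function $\psi_t$ passes linearly from $t_i$ to $t_j$.
These cylinders contribute exactly $AE(t)$ to $\int|\nabla\psi_t|^p$.
Elsewhere $\nabla\psi_i$ is supported in a layer along $\partial U_i$ of
thickness $(1+o(1))\ell/\rho$, in which $|\nabla\psi_i|=\rho/\ell+O(1)$. So
as $\ell\to0$, the integral of $\ell^{p-1}|\nabla\psi_i|^p$ outside the
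cylinders tends to the integral of $\rho^{p-1}$ over
$\partial U_i-\bigcup_jD_{ij}$. This can be made arbitrarily small by the
choice of $\rho$. We may therefore fix $\rho$, and then $\ell$, so that
\begin{equation}\label{upper}
A^{-1}\int|\nabla\psi_t|^p\leq E(t)+\frac\varepsilon2\sum m_i|t_i|^p
\qquad\textrm{for all }t.
\end{equation}
Let $G=B-\bigcup\overline K_i$. H\"older's inequality along the axial
segments of the cylinders, followed by Minkowski's inequality, gives a
constant $C$ with
\begin{equation}\label{lower}
(AE(t))^{1/p}\leq\|\nabla v\|_{L^p(G)}+C\sum_i\|v-t_i\|_{L^p(\partial K_i)}
\end{equation}
for all $v\in W^{1,p}(G)$ and all $t$.

{\bf Step 2} (The masses). For $V$ continuous on $\overline B$, let
$$R_V(u)=\int_B(|\nabla u|^p+V|u|^p)\Big/\int_B|u|^p.$$
We find $V$ and $\alpha$ such that $\alpha R_V$ is $\varepsilon$-close to
$f$. For $x,y\in\R^n$ put
$$D(x,y)=|x+y|^p-|x|^p-p|x|^{p-2}x\cdot y.$$
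This is continuous, homogeneous of degree $p$, non-negative, and positive
when $y\neq0$. By compactness of $\{|y|=1,\ \theta|x|^p\leq1\}$, for each
$\theta>0$ there is a constant $C_\theta$ with
\begin{equation}\label{convex}
|y|^p\leq C_\theta D(x,y)+\theta|x|^p.
\end{equation}

Let $H$ be a large parameter. Put $\theta=H^{-p-1}$, and choose
$0<\delta\leq1/H$ with $C_\theta\delta^{p-1}\leq1/H$. Divide $K_i$ into its
{\em collar}, where $\dist(x,\partial K_i)\leq\delta$, and its {\em core},
the remainder. Let $\chi$ be the function which is $0$ on $(-\infty,0]$ and
$1$ on $[1,\infty)$, with $\chi'(s)$ proportional to $\exp(-1/(s(1-s)))$ in
between. Define $\phi=1$ outside the $K_i$, and
$$\phi(x)=1+(h_i-1)\,\chi\big(\dist(x,\partial K_i)/\delta\big)
\quad\textrm{on }K_i,\qquad h_i=H\big(m_i/\mathrm{vol}\,K_i\big)^{1/p}.$$
Every positive power of $\chi'$ is smooth, and hence so is
$$V_0=\phi^{1-p}\,\mathrm{div}(|\nabla\phi|^{p-2}\nabla\phi).$$
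Writing $u=\phi v$ and integrating by parts, we get Picone's identity
(compare \cite{AH})
\begin{equation}\label{picone}
J(u):=\int_B(|\nabla u|^p+V_0|u|^p)=\int_BD(v\nabla\phi,\phi\nabla v).
\end{equation}
The last integrand equals $|\nabla v|^p$ on $G$, and $h_i^p|\nabla v|^p$ on
the $i$-th core.

Choose a continuous function $c$ on $\overline B$ equal to $c_i$ on $K_i$,
and put $\alpha=H^p/A$ and $V=V_0+c/\alpha$. Then
\begin{equation}\label{scaled}
\alpha R_V(u)=\frac{A^{-1}J(u)+H^{-p}\int c|u|^p}{H^{-p}\int|u|^p}.
\end{equation}
Define $\iota t=\phi\psi_t$. Let the $i$-th co-ordinate $\tau_i$ of $\tau u$
be the mean of $v=u/\phi$ over a closed ball in $K_i$, chosen independently
of $H$. We claim that {\bf (i)} and {\bf (ii)} hold for large $H$.

Since $\psi_t$ is constant on each $K_i$, we have
$J(\iota t)=\int|\nabla\psi_t|^p$. As $H\to\infty$,
$$H^{-p}\int|\iota t|^p\to\sum m_i|t_i|^p,\qquad
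H^{-p}\int c|\iota t|^p\to\sum c_im_i|t_i|^p,$$
uniformly for $|t|=1$. So {\bf (i)} follows from (\ref{upper}).

Suppose {\bf (ii)} fails for functions $u=u_H$ along a sequence $H\to\infty$.
Normalise them so that $H^{-p}\int|u|^p=1$. Below, $C$ denotes constants
independent of $H$. By (\ref{scaled}) we have $J(u)\leq C$. On the $i$-th
core this gives $\int|\nabla v|^p\leq CH^{-p}$, while the normalisation gives
$\int|v|^p\leq C$ there. In particular $|\tau_i|\leq C$. The cores are
uniformly bi-Lipschitz equivalent to $K_i$. Hence, by the Poincar\'e and
trace inequalities, $v-\tau_i$ has $L^p$ norm at most $C/H$ both on the core
and on its boundary.

Identify the collar with $\partial K_i\times[0,\delta]$, and consider the
finite number
$$\Theta=\sup_{0\leq s\leq\delta}
\|v(\cdot,s)-v(\cdot,\delta)\|^p_{L^p(\partial K_i)}.$$
We have $\phi\geq1$ and $|\nabla\phi|\leq CH/\delta$. So H\"older's
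inequality, (\ref{convex}) and (\ref{picone}) give, with integrals over the
collar,
\begin{eqnarray*}
\Theta\;\leq\;C\delta^{p-1}\int|\phi\nabla v|^p
&\leq&CC_\theta\delta^{p-1}J(u)+C\theta H^p\delta^{-1}\int|v|^p\\
&\leq&C(1+\Theta)/H.
\end{eqnarray*}
Thus $\Theta\to0$. Passing to a subsequence on which $\tau u\to t$, we
conclude that
$$\|v-t_i\|_{L^p(\partial K_i)}\to0,\qquad
H^{-p}\int_{K_i}|u|^p\to m_i|t_i|^p.$$
On $G$ we have $u=v$, and both the gradient and the boundary values of $v$
are bounded in $L^p$. Hence so is $v$, and $H^{-p}\int_G|u|^p\to0$. It
follows that $\sum m_i|t_i|^p=1$ and
$H^{-p}\int c|u|^p\to\sum c_im_i|t_i|^p$. Moreover
$E(t)\leq\liminf A^{-1}J(u)$, by (\ref{lower}) and (\ref{picone}). Therefore
$t\neq0$ and
$$\lim f(\tau u)=f(t)\leq\liminf\alpha R_V(u),$$
which contradicts the choice of $u$. The claim is proved, and we now fix $H$.

{\bf Step 3} (The holes). Adding a constant to $V$ adds the same constant to
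$R_V$. We may thus assume that $V>0$ and that $\alpha R_V+\beta$ is
$\varepsilon$-close to $f$. That holes can imitate a positive potential is
well known \cite{CM}, \cite{AB}; we include the argument needed here. For
$0<r<s$ let
$$\kappa(r,s)=\Big(\int_r^s(\omega x^{n-1})^{-1/(p-1)}dx\Big)^{1-p},$$
where $\omega$ is the area of $S^{n-1}$. Let $\overline u(r)$ denote the mean
of $u$ over the sphere of radius $r$ about a given centre. The inequalities
of Jensen and H\"older give
\begin{equation}\label{capacity}
\int_{r<|x|<s}|\nabla u|^p\geq\kappa(r,s)\,|\overline u(s)-\overline u(r)|^p,
\end{equation}
with equality for a certain radial function increasing from $0$ to $1$. Note
that $\kappa(r,s)\to\infty$ as $r\to s$, and that $\kappa(r,s)\to0$ as
$r\to0$ because $p\leq n$.

Consider the closed cubes $I\subset B$ of a grid of mesh $h$, with centres
$x_I$. Given $0<\eta<1/2$, choose $r_I<\eta h$ with
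$\kappa(r_I,\eta h)=V(x_I)h^n$. Let $\Omega_h$ be $B$ with the closed balls
of centres $x_I$ and radii $r_I$ removed. The Poincar\'e and trace
inequalities in a cube give
\begin{equation}\label{means}
h^n\Big|\overline u(\eta h)-h^{-n}\int_Iu\Big|^p
\leq C(\eta)\,h^p\int_I|\nabla u|^p,
\end{equation}
the spherical mean being taken about $x_I$. We let $\eta=\eta(h)\to0$ as
$h\to0$, so slowly that $C(\eta)h^p\to0$. The union $N_h$ of the balls of
radius $\eta h$ about the $x_I$ then has measure tending to zero.

Let $z_h$ equal $0$ on the holes, $1$ outside $N_h$, and the extremal
function of (\ref{capacity}) on each annulus in between. The functions
$u=\iota t$ are Lipschitz with compact support, so
$z_hu\in W^{1,p}_0(\Omega_h)$. Uniformly for $|t|=1$, we have $z_hu\to u$ in
$L^p$ and
$$\int_{N_h}|z_h\nabla u|^p\to0,\qquad
\int_{N_h}|u\nabla z_h|^p\to\int_BV|u|^p,$$
the last by convergence of Riemann sums. Hence
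$R(z_h\iota t)\to R_V(\iota t)$. So {\bf (i)} holds on $\Omega_h$ for small
$h$, with the linear map $t\mapsto z_h\iota t$.

We keep the same $\tau$, extending functions on $\Omega_h$ by zero. Suppose
{\bf (ii)} fails for functions $u_h$ of unit $L^p$ norm along a sequence
$h\to0$. They are bounded in $W^{1,p}_0(B)$, so we may assume that they
converge to some $u\neq0$, weakly in $W^{1,p}_0(B)$ and strongly in $L^p$.
The functions equal to $\nabla u_h$ outside $N_h$ and to zero on $N_h$
converge weakly to $\nabla u$. By (\ref{means}), the step functions with
value $\overline u_h(\eta h)$ on each $I$ converge to $u$ in $L^p$. Using
lower semicontinuity and (\ref{capacity}) respectively, we get
$$\liminf\int_{B-N_h}|\nabla u_h|^p\geq\int_B|\nabla u|^p,\qquad
\liminf\int_{N_h}|\nabla u_h|^p\geq\int_BV|u|^p.$$
Thus $R_V(u)\leq\liminf R(u_h)$, while $\tau u_h\to\tau u$. Condition {\bf
(ii)} for $\alpha R_V+\beta$ at $u$ now implies {\bf (ii)} for
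$\alpha R+\beta$ at $u_h$ when $h$ is small. This contradiction completes the
proof.
\end{proof}

We next extract a bilinear model from bipartite graphs. Write $p'=p/(p-1)$,
and $x^{\langle s\rangle}=|x|^s\,\mathrm{sign}(x)$ for real $x$.

\begin{prop}\label{bilinear}
If $b_{ij}\geq0$ and $m_i,m'_j>0$, then the function
$$f(x,y)=-\frac{\sum b_{ij}\,x_i^{\langle p-1\rangle}y_j}
{\sum m_i|x_i|^p+\sum m'_j|y_j|^p}$$
is realisable.
\end{prop}

\begin{proof}
Apply Proposition \ref{graph} with the variables $x_i$ and $\delta y_j$, with
masses $m_i$ and $\delta^{-p}m'_j$, and with coefficient $b_{ij}/(p\delta)$
on the edge joining them. For suitable $c_i$ this shows that
$$\frac{(p\delta)^{-1}\sum b_{ij}\,(|x_i-\delta y_j|^p-|x_i|^p)}
{\sum m_i|x_i|^p+\sum m'_j|y_j|^p}$$
is realisable. Since $|\cdot|^p$ is of class $C^1$, these functions converge
uniformly to $f$ as $\delta\to0$.
\end{proof}

So far we have not used the hypothesis $p\neq2$. It enters through the
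following classical fact, the uniqueness of the spectral measure of a
symmetric stable law.

\begin{thm}[see \cite{Kan}, \cite{Ney}]\label{cosine}
Let $1<q<2$. If $\sigma'$ is an even finite signed measure on $S^{d-1}$ and
$\int|v\cdot\xi|^q\,d\sigma'(\xi)=0$ for all $v$, then $\sigma'=0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Put $q=\min\{p,p'\}$, so that $1<q<2$. Embed $Y_r$ equivariantly in the
boundary of a cross-polytope, and hence in a sphere $S^{d-1}$. Choose
symmetric open sets $O_1\subset\cdots\subset O_r$ in the sphere, with
$Y_l\subset O_l$ and with odd retractions $r_l\co O_l\to Y_l$. Increasing
$d$, we may assume that $O_r\neq S^{d-1}$.

We first construct a seminorm on $\R^d$ which is larger on $Y_l$ than outside
$O_l$. Let $F$ be a sum of even continuous functions $S^{d-1}\to[0,1]$, of
which the $l$-th equals $1$ on $Y_l$ and $0$ outside $O_l$. Then
$F\geq r-l+1$ on $Y_l$ and $F\leq r-l$ outside $O_l$, so that
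\begin{equation}\label{gap}
\min_{Y_l}F>\max_{S^{d-1}-O_l}F\qquad(l=1,\ldots,r).
\end{equation}
This condition survives small uniform perturbations of $F$, and composition
with strictly increasing functions. Let $\sigma$ be the uniform probability
measure on the sphere. By Theorem \ref{cosine} and the Hahn--Banach Theorem,
the functions $v\mapsto\int|v\cdot\xi|^qg(\xi)\,d\sigma(\xi)$, with $g$ even
and continuous, are dense in the even continuous functions. So one of them
satisfies (\ref{gap}). Adding a constant to $g$ only adds a constant to this
function, so after rescaling we may assume that $g\sigma$ is a probability
measure. Approximating it weakly, we obtain an even, finitely supported
probability measure $\sigma_1$ for which the seminorm
$$N(v)=\Big(\int|v\cdot\xi|^q\,d\sigma_1(\xi)\Big)^{1/q}$$
satisfies (\ref{gap}). Note that $N(v)\leq|v|$. Fix numbers $a_l$, $b_l$ with
$$\min_{Y_l}N>a_l>b_l>\max_{S^{d-1}-O_l}N.$$

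For a unit vector $v$, let $\gamma$ be the norm of $\xi\mapsto v\cdot\xi$ in
$L^{q'}(\sigma)$; it does not depend on $v$. Put
$\zeta_v(\xi)=\gamma^{-q'}(v\cdot\xi)^{\langle q'-1\rangle}$. Given a
probability measure $\sigma_2$ on the sphere and $\zeta\in L^q(\sigma_2)$,
let $\Pi\zeta=\int\zeta(\xi)\,\xi\,d\sigma_2(\xi)\in\R^d$. For every
$\delta>0$ we can choose $\sigma_2$ even and finitely supported, so that
\begin{equation}\label{approx}
|\Pi\zeta|\leq(\gamma+\delta)\|\zeta\|_q,\qquad
|\Pi\zeta_v-v|\leq\delta,\qquad\|\zeta_v\|_q\leq\gamma^{-1}+\delta
\end{equation}
for all $\zeta$ and all unit vectors $v$. Indeed, for $\sigma_2=\sigma$ these
hold with $\delta=0$, by H\"older's inequality and rotational symmetry. The
integrals of $|v\cdot\xi|^{q'}$ and $\zeta_v(\xi)\xi$, which control all three
estimates, converge uniformly in $v$ as $\sigma_2\to\sigma$ weakly.

For $K\geq1$ define $T\co L^q(\sigma_2)\to L^q(\sigma_1)$ by the non-negative
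kernel $K+\xi\cdot\xi'$, that is,
$$(T\zeta)(\xi)=K\int\zeta\,d\sigma_2+\xi\cdot\Pi\zeta.$$
Put $\Lambda(\zeta)=\|T\zeta\|_q/\|\zeta\|_q$. We claim that if $K$ is large
and $\delta$ small, then for each $l$ there are odd maps
\begin{equation}\label{maps}
\Sigma Y_l\to\{\Lambda\geq\gamma a_l\},\qquad
\{\Lambda\geq\gamma b_l\}\to\Sigma Y_l.
\end{equation}
Regard $\Sigma Y_l$ as the set of unit vectors $(s,tv)\in\R\times\R^d$ with
$t\geq0$ and $v\in Y_l$. The first map sends $(s,tv)$ to $\zeta=s+t\zeta_v$.
The even and odd parts of $T\zeta$ are $Ks$ and $t\,\xi\cdot\Pi\zeta_v$, and
neither has larger norm than $T\zeta$. Hence by (\ref{approx}) we have
$T\zeta\neq0$ and
$$\frac{\|\zeta\|_q}{\|T\zeta\|_q}\leq
\frac1K+\frac{\gamma^{-1}+\delta}{\min_{Y_l}N-\delta}\leq\frac1{\gamma a_l}$$
for suitable $K$ and $\delta$. For the second map, let
$\Gamma=\{x\neq0\mid x/|x|\in O_l\}$. Define an odd map
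$\varrho\co\R^d\to\R^d$ by
$\varrho(x)=\dist(x,\R^d-\Gamma)\,r_l(x/|x|)$ on $\Gamma$, and $\varrho(x)=0$
elsewhere. Suppose that $\Lambda(\zeta)\geq\gamma b_l$ and
$\int\zeta\,d\sigma_2=0$. Then
$$N(\Pi\zeta)=\|T\zeta\|_q\geq\gamma b_l\|\zeta\|_q
\geq\frac{\gamma b_l}{\gamma+\delta}\,|\Pi\zeta|,$$
which forces $\Pi\zeta\in\Gamma$ when $\delta$ is small. So the vector
$(\int\zeta\,d\sigma_2,\varrho(\Pi\zeta))$ never vanishes on
$\{\Lambda\geq\gamma b_l\}$. Normalising it gives the second map.

Now consider the function $W(\eta,\zeta)=\int\eta\,T\zeta\,d\sigma_1$ on
$$S=\{(\eta,\zeta)\in L^{q'}(\sigma_1)\times L^q(\sigma_2)\mid
\|\eta\|_{q'}^{q'}+\|\zeta\|_q^q=1\}.$$
Let $c_0$ be the maximum of $\|\eta\|_{q'}\|\zeta\|_q$ on $S$. By H\"older's
inequality, $W(\eta,\zeta)\leq c_0\Lambda(\zeta)$ whenever $\zeta\neq0$.
Conversely, suppose $T\zeta\neq0$. Rescale $(T\zeta)^{\langle q-1\rangle}$
and $\zeta$ by positive factors, so that they have the norms at which $c_0$
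is attained. This gives a point of $S$ where $W=c_0\Lambda(\zeta)$, depending
oddly and continuously on $\zeta$. By (\ref{maps}), the function $-W$
therefore displays $\Sigma Y_l$ on $[-c_0\gamma a_l,-c_0\gamma b_l]$.

Finally, substitute $(\eta,\zeta)=(x^{\langle p-1\rangle},y)$ if $p<2$, and
$(\eta,\zeta)=(y,x^{\langle p-1\rangle})$ if $p>2$. In either case this is an
odd homeomorphism from the sphere $\|x\|_p^p+\|y\|_p^p=1$ to $S$. It turns
$-W$ into the restriction of a function $f$ as in Proposition \ref{bilinear}.
This $f$ is realisable and displays every $\Sigma Y_l$, as required.
\end{proof}

\section{Examples.}

Combining Theorem \ref{main} with the weight estimates of Section 2, we
obtain the domains promised in the Introduction. In both Examples, $n$ and
$p$ are arbitrary subject to (\ref{range}).

\begin{exam}\label{far}
Let $k\geq4$. We will show that there is a perforated ball in $\R^n$ with
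$\lambda_k<\mu_4$.

Take $Y=P_{2k+1}$. By Propositions \ref{lens} and \ref{join} we have
$\gen(\Sigma Y)\geq\gen(Y)>k$, while $\ind(\Sigma Y)=3$. Theorem \ref{main}
provides a domain whose Rayleigh quotient displays $\Sigma Y$ on some interval
$[a,b]$. Proposition \ref{read} then gives $\lambda_k\leq a<b\leq\mu_4$.
\end{exam}

\begin{exam}\label{strict}
Let $k\geq4$ and $r\geq1$. We will show that there is a perforated ball in
$\R^n$ which satisfies (\ref{chain}) and has at least $r$ distinct eigenvalues
in $(\mu_k,\nu_k)$.

For $l\geq1$, form $Q_l$ from the cylinder $S^1\times[-1,1]$ by identifying
$(z,s)$ with $(z',s)$ whenever $s=\pm1$ and $(z/z')^{2^l}=1$. Give it the
free involution $(z,s)\mapsto(-z,-s)$. Thus $Q_1$ is the Klein bottle, and
$H^2(Q_l;\Z)=\Z/2^l$. Collapsing each end circle to a point gives an odd map
$Q_l\to S^2$. The induced map $\overline Q_l\to\R P^2$ is an isomorphism on
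$H^2(-;\Z/2)$, so $\ind(Q_l)=3$.

The space $P_2=\R P^3$ contains the circle $P_1$. It also has an odd map to
$S^2$: writing the involution on unit quaternions as $x\mapsto x\mathbf{i}$,
we may take $x\mapsto x\mathbf{j}x^{-1}$. Define
$$Y_0=P_1,\quad Y_1=P_2,\quad Y_{l+1}=Y_l\sqcup Q_l\ \ (1\leq l\leq r+1),
\quad Y_{r+3}=Y_{r+2}\sqcup S^2,$$
and put $X_l=S^{k-4}\ast Y_l$. The $X_l$ are the suspensions of a nested
family of free complexes. So by Theorem \ref{main} there is a perforated ball
whose Rayleigh quotient displays each $X_l$ on an interval $[a_l,b_l]$. Every
$Y_l$ has an odd map to $S^2$, and hence $\gen(X_l)\leq k$. We now apply
Proposition \ref{read} repeatedly.

Since $X_0=S^{k-2}$, we have $\nu_{k-1}\leq a_0<b_0\leq\lambda_k$. By
Propositions \ref{lens} and \ref{join}, $\ind(X_1)=k-1$ but $e^{k-1}\neq0$ on
$\overline X_1$. This class has weight at least $k-1$, so $\gen(X_1)=k$ by
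Proposition \ref{weight}. Hence $\lambda_k\leq a_1<b_1\leq\mu_k$. Next,
$X_{l+1}$ contains $Z_l=S^{k-4}\ast Q_l$ for $1\leq l\leq r+1$, and
$\ind(Z_l)=k$. In particular $\mu_k\leq c(X_2)$.

We claim that there is no odd map $X_{l+1}\to X_l$ for $2\leq l\leq r+1$, and
no odd map $S^{k-1}\to X_{r+2}$. Let $Z$ be one of the $Z_l$, or $S^{k-1}$,
and let $g\co Z\to S^{k-1}$ be odd. On $\R P^{k-1}$ the class $w^{k-1}$ is
the transfer of the mod $2$ fundamental class of the sphere. Since
$w^{k-1}\neq0$ on $\overline Z$, naturality of the transfer shows that $g^*$
is non-zero on $H^{k-1}(-;\Z/2)$. So $g^*$ carries the integral fundamental
class to a generator of $H^{k-1}(Z_l;\Z)=\Z/2^l$, or to an element of
infinite order if $Z=S^{k-1}$. On the other hand, for $2\leq l\leq r+2$ the
group
$$H^{k-1}(X_l;\Z)\cong H^2(Y_l;\Z)
\cong\Z/2\oplus\bigoplus_{i=1}^{l-1}\Z/2^i$$
is annihilated by $2^{l-1}$. Hence $g$ cannot factor through $X_l$ when $Z$
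is $Z_l$ or $S^{k-1}$. As $X_l$ has an odd map to $S^{k-1}$, the claim
follows.

The claim gives $c(X_l)\leq a_l<b_l\leq c(X_{l+1})$ for $2\leq l\leq r+1$,
and similarly $c(X_{r+2})<\nu_k$. Finally $X_{r+3}$ contains $S^{k-1}$ and
has genus $k$, so that $\nu_k\leq a_{r+3}<b_{r+3}\leq\lambda_{k+1}$.
Altogether
$$\nu_{k-1}<\lambda_k<\mu_k<c(X_3)<\cdots<c(X_{r+2})<\nu_k<\lambda_{k+1}.$$
The numbers $c(X_3),\ldots,c(X_{r+2})$ are eigenvalues by Theorem
\ref{principle}. The three sequences are non-decreasing and satisfy
$\lambda_j\leq\mu_j\leq\nu_j$, so these eigenvalues occur in none of them.
For the same reason, each of $\lambda_k$, $\mu_k$ and $\nu_k$ is absent from
the other two sequences.
\end{exam}

\begin{rem}
The hypothesis $n\geq3$ was used only to embed graphs, and the hypothesis
$p\leq n$ only to ensure that small holes have small capacity. The hypothesis
$p\neq2$ is of course essential. For $q=2$ the seminorm $N$ is the square
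root of a quadratic form, and Theorem \ref{cosine} fails.
\end{rem}

\begin{questions}
Can the three sequences differ on a planar domain, or on a convex one? Does
Theorem \ref{main} remain true when $p>n\geq3$?
\end{questions}

\end{document}
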